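# A phase transition for the most visited site of the fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the most visited site of the one-dimensional fractional Brownian motion is transient if and only if the Hurst index $H$ exceeds $1/5$, and we determine the exponent of its rate of escape. For $H=1/2$ these results are due to Bass and Griffin and to Bass. The proof rests on a strong, many-scale form of the central limit theorem of Hu, Nualart and Xu.

## 1. Introduction

Let $\{B_t,\ t\ge0\}$ be a real-valued fractional Brownian motion (fBm) with Hurst index $H\in(0,1)$. Its occupation measure up to time $t$ has a jointly continuous density $L_t(x)$, the local time; see [7]. In dimension one, the theorem of Hu, Nualart and Xu [9] states that if $H>1/2$, and $f$ has integral zero and decays fast enough, then
$$
n^{(H-1)/2}\int_0^{nt}f(B_s)\,ds\ \xrightarrow{\ \mathcal L\ }\ \Big(c_H\int_{\mathbb R}|\hat f(\xi)|^2|\xi|^{-1/H}d\xi\Big)^{1/2}\,\mathcal W(L_t(0)),\tag{1.1}
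$$
where $\mathcal W$ is an independent Brownian motion. Smaller Hurst indices were treated in [17, 10, 8]. By scaling, (1.1) says that near the origin $x\mapsto L_t(x)$ fluctuates like $\sqrt{L_t(0)}$ times an independent Gaussian field of regularity
$$
\beta=\frac{1-H}{2H}.
$$

For Brownian motion this is an infinitesimal form of the Ray–Knight theorem. It is natural to ask whether the pathwise consequences of that theorem survive without the Markov property. One of the best known concerns the set of most visited sites,
$$
\mathcal V_t=\Big\{x\in\mathbb R:\ L_t(x)=\sup_yL_t(y)\Big\}.
$$
Such sites were introduced by Erdős and Révész [6] and by Bass and Griffin [4]. The latter proved that, although Brownian motion is recurrent, its most visited site is transient. Our main result settles this question for every Hurst index.

**Theorem 1.1.** *The following statements hold almost surely, for every choice of $V_t\in\mathcal V_t$.*

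*(i) Let $H>1/5$ and $\gamma_H=\max\{1,\frac{2H}{5H-1}\}$. Then*
$$
\liminf_{t\to\infty}\frac{(\log t)^\gamma}{t^H}\,|V_t|=\begin{cases}\infty,&\gamma>\gamma_H,\\ 0,&\gamma<\gamma_H.\end{cases}
$$

*(ii) Let $H=1/5$. Then $V_t\neq0$ for all $t>0$, and*
$$
\liminf_{t\to\infty}\ e^{(\log t)^\gamma}\,|V_t|=\begin{cases}\infty,&\gamma>2,\\ 0,&\gamma<2.\end{cases}
$$

*(iii) Let $H<1/5$. Then $\mathcal V_t=\{0\}$ for arbitrarily large $t$.*

*In particular, $|V_t|\to\infty$ if and only if $H>1/5$.*

There are thus two transitions. The exponent $\gamma_H$ keeps its Brownian value $1$ for $H\ge1/3$, and it increases to infinity as $H$ decreases from $1/3$ to $1/5$.

For $H=1/2$, Bass and Griffin [4] proved (i) for $\gamma>11$ and for $\gamma<1$. The critical value $1$ was put forward by Lifshits and Shi [13] and established by Bass [2]. Transience has been extended to symmetric stable processes [3] and to classes of symmetric Lévy and Markov processes [14, 5, 12]; see also the survey [18]. These works rely on Ray–Knight or isomorphism theorems, which are not available for the fBm. To our knowledge, neither transience nor recurrence was known for any $H\ne1/2$.

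Here is a heuristic explanation of the exponents. At a fixed time, $V_t$ lies in $[-\epsilon,\epsilon]$ with probability about $\epsilon$. What matters is the probability $q(\epsilon)$ that this happens for some $t\in[1,2]$. If $\beta\le1$, that is $H\ge1/3$, the freedom to choose $t$ gains almost nothing, and $q(\epsilon)\approx\epsilon$.

If $1<\beta<2$, then $L_t$ is differentiable and two things are required. The slope at $0$ must be of order $\epsilon^{\beta-1}$, and the graph must stay below its tangent at $0$ outside $[-\epsilon,\epsilon]$. The first requirement costs nothing, because the slope crosses zero as $t$ varies. This leaves $q(\epsilon)\approx\epsilon^{2-\beta}$. If $\beta=2$, that is $H=1/5$, the curvature of $L_t$ at scale $e^{-j}$ behaves like a random walk in $j$ which must stay negative, so $q(\epsilon)\approx(\log1/\epsilon)^{-1/2}$. If $\beta>2$, the curvature converges and $q$ is bounded below.

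These events are rare and involve many scales at once, so (1.1) does not control them. We reveal the fBm scale by scale, rather than in time, which turns the local time into a martingale. This yields a coupling of its fine structure with a Gaussian field independent of the coarse structure (Proposition 3.1). The coupling says nothing about the largest scales. For the lower bound on $q$ we therefore force the large and intermediate scales to be strongly concave, at negligible cost, before using it.

Some ingredients come from earlier work. Martingales in the time variable were applied to (1.1) in [10]. The passage from conditional second moments to all moments is in the spirit of [11]. The counting of supporting lines in Proposition 3.2 follows Sinai [20] and Molchan [15, 16], who found the corresponding exponents for the fBm and its integral.

Section 2 introduces the decomposition into scales and the moment estimates. Section 3 contains the proof of Theorem 1.1, and two auxiliary lemmas are in the Appendix. The letters $c$ and $\kappa$ stand for positive constants, respectively large and small, which depend only on $H$ and need not be the same at each occurrence.

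## 2. Preliminaries

We write $X\preceq A$ if $\|X\|_{L^p}\le cp^cA$ for all $p\ge2$. This implies
$$
P(|X|>\lambda A)\le c\exp(-\lambda^\kappa),\qquad\lambda>0.\tag{2.1}
$$
The maximum of $n$ such variables is $\preceq A\log^c(2n)$.

Fix a smooth function $\chi\ge0$ with compact support in $(0,1)$, and a white noise $W$ on $\mathbb R\times(0,\infty)$. With $\chi$ suitably normalized,
$$
B_t=\iint a^{H-1}\Big[\chi\Big(\frac{t-u}a\Big)-\chi\Big(\frac{-u}a\Big)\Big]W(du,da)\tag{2.2}
$$
is an fBm, since it is Gaussian and $H$-self-similar with stationary increments. For $0<\theta\le1$ set
$$
Z^\theta_t=\iint_{a\le\theta}a^{H-1}\chi\Big(\frac{t-u}a\Big)W(du,da),\qquad B^\theta=B-Z^\theta .
$$
The process $Z^\theta$ is stationary, and $Z_t^\theta$ depends only on the noise in $[t-\theta,t]\times(0,\theta]$. Its density $\varphi_\theta$ is centered normal with variance $\sigma^2\theta^{2H}$, for some $\sigma>0$. The process $B^\theta$ is smooth, and its derivative is stationary with variance at most $c\theta^{2H-2}$.

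All $\sigma$-fields are completed. Let $\mathcal F_s$ be generated by the noise in $\{u\le s\}$, and $\mathcal A_s$ by the noise in $\{u\le s\}\cup\{a>1\}$. Put
$$
\mathbf P=P(\,\cdot\mid\mathcal A_1),\qquad h=B^1 .
$$
Under $\mathbf P$ the function $h$ is deterministic. Constants in estimates under $\mathbf P$ will not depend on the conditioning.

For an interval $I=[t_0,t_1]$ write $L_I=L^0_I=L_{t_1}-L_{t_0}$. If $t_0\ge2$, let $\mathcal G_\theta$ be generated by the noise outside $[t_0-\theta,t_1]\times(0,\theta]$. Then $\mathcal A_1\subset\mathcal G_\theta$, the process $B^\theta$ is $\mathcal G_\theta$-measurable, and $(Z^\theta_s)_{s\in I}$ is independent of $\mathcal G_\theta$. Hence
$$
L_I^\theta(x):=\int_I\varphi_\theta(x-B_s^\theta)\,ds=\mathbf E\,[L_I(x)\mid\mathcal G_\theta].
$$

For a real distribution $\mu$ we denote by $\mu(F)$ its action on $F$, and we set
$$
\|\mu\|^2=\int|\hat\mu(\xi)|^2(1+|\xi|)^{-1/H}d\xi .
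$$
A random function $F$ has *size* $A$ if $\mu(F)\preceq A\|\mu\|$ for all Schwartz functions $\mu$. The bound then extends by density to all $\mu$ of finite norm.

**Lemma 2.1.** *Let $|J|\le1$, $I\subset[2,\infty)$, $|I|\le T$, $T\ge1$ and $0\le\theta\le1$.*

*(i) $L_J$ has size $|J|^{(1-H)/2}$ under $P$, and also under $\mathbf P$ if $J\subset[1,\infty)$.*

*(ii) $L_I^\theta-L_I^1$ has size $\sqrt T$ under $\mathbf P$.*

*(iii) Under $\mathbf P$, $(L_I-L_I^\theta)(x)\preceq T\theta^\kappa$ for every $x$. If $\beta>1$, the same holds for $(L_I-L_I^\theta)'(x)$.*

*Proof.* Fix $s_0\in J$. Then $B_{s_0+s}$ is the sum of an $\mathcal A_{s_0}$-measurable term and a centered Gaussian process $U_s$ independent of $\mathcal A_{s_0}$. For $0<s<t\le1$ we have $\operatorname{Var}U_s\ge\sigma^2s^{2H}$ and $\operatorname{Var}(U_t-U_s)\le(t-s)^{2H}$. The noise after time $s_0+s$ gives $\operatorname{Var}(\xi_1U_s+\xi_2U_t)\ge\sigma^2\xi_2^2(t-s)^{2H}$. By the triangle inequality in $L^2$,
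$$
\operatorname{Var}(\xi_1U_s+\xi_2U_t)\ge\kappa(\xi_1+\xi_2)^2s^{2H}+\kappa\xi_2^2(t-s)^{2H}.
$$
With $g(\xi)=\min(|J|,|\xi|^{-1/H})$, Fourier inversion gives
$$
E\Big[\Big(\int_{s_0}^{\max J}\mu(B_s)\,ds\Big)^2\,\Big|\,\mathcal A_{s_0}\Big]\le c\iint|\hat\mu(\xi_1)\hat\mu(\xi_2)|\,g(\xi_1+\xi_2)g(\xi_2)\,d\xi_1d\xi_2 .
$$
One of $|\xi_1+\xi_2|$ and $|\xi_2|$ is at least $|\xi_1|/2$, so
$$
g(\xi_1+\xi_2)g(\xi_2)\le c\,g(\xi_1)g(\xi_2)+c\,g(\xi_1+\xi_2)\sqrt{g(\xi_1)g(\xi_2)} .
$$
By the inequalities of Cauchy–Schwarz and Young, the double integral is at most $c\int g\int|\hat\mu|^2g\le c|J|^{1-H}\|\mu\|^2$. Thus the continuous martingale $E[\mu(L_J)\mid\mathcal A_s]$, $s\in J$, has initial value and BMO norm at most $K=c|J|^{(1-H)/2}\|\mu\|$. The John–Nirenberg inequality gives $E[|\mu(L_J)|^p\mid\mathcal A_{\min J}]\le(cpK)^p$, which proves (i).

For (ii), cut $I$ into consecutive intervals $J$ of length one, the last possibly shorter. Under $\mathbf P$ the variables $\mu(L_J-L_J^1)$ are centered, and those of even rank are independent, as are those of odd rank. The Marcinkiewicz–Zygmund inequality gives the case $\theta=0$. Conditioning on $\mathcal G_\theta$ gives the general case.

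For (iii), let $\mu$ be $\delta_x$, or $\delta_x'$ if $\beta>1$, and let $f=\mu*\varphi_{\theta^{1/4}}$. Since $\|\mu-f\|\le c\theta^\kappa$, part (ii) handles $\mu-f$. Finally,
$$
|f(L_I-L_I^\theta)|\le\sup|f'|\int_I(|Z_s^\theta|+\sigma\theta^H)\,ds\preceq T\theta^{H/4}.\qquad\square
$$

Define $RF(x)=F(x)-F(0)$ if $\beta\le1$, and $RF(x)=F(x)-F(0)-xF'(0)$ if $\beta>1$. For $0<|x|\le1$ put
$$
w(x)=\begin{cases}|x|^{\min(\beta,2)},&\beta\ne1,2,\\ |x|^\beta\sqrt{\log(e/|x|)},&\beta=1,2,\end{cases}\qquad
\nu_x(F)=\frac{RF(x)}{w(x)},\qquad[F]_\epsilon=\sup_{\epsilon\le|x|\le1,\ x\ne0}|\nu_x(F)| .
$$
For $\beta\le2$ and $0<\epsilon\le1$ we set
$$
q(\epsilon)=\begin{cases}\epsilon,&\beta\le1,\\ \epsilon^{2-\beta},&1<\beta<2,\\ (\log(e/\epsilon))^{-1/2},&\beta=2,\end{cases}\qquad N(\epsilon)=-\log q(\epsilon).
$$
Note that $x^2\le q(|x|)w(x)$, with equality if $\beta>1$. Lemma A.1 bounds $[F]_\epsilon$ and other suprema in terms of the size of $F$.

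We now introduce the Gaussian fields that approximate the local time. Let $k(u)=\int\chi(s)\chi(s+u)\,ds$, $v(u)=E(h_{|u|}-h_0)^2$ and
$$
\Psi(\xi)=\frac{\xi^2}{2\pi}\int_{-1}^1k(u)\,e^{-(\sigma^2+v(u)/2)\xi^2}du .
$$
For $0\le\theta'<\theta\le1$, let $G^{\theta',\theta}$ be the continuous centered stationary Gaussian process on $\mathbb R$ such that
$$
E\,\mu(G^{\theta',\theta})^2=\int|\hat\mu(\xi)|^2S(\xi)\,d\xi,\qquad S(\xi)=\int_{\theta'}^\theta\Psi(a^H\xi)\,da .\tag{2.3}
$$
A change of variable gives three facts. First, $S\le c(1+|\xi|)^{-1/H}$, so $G^{\theta',\theta}$ has size $1$. Second, if $\theta'\le\theta/4$, then $S\ge\kappa|\xi|^{-1-2\beta}$ for $\theta^{-H}\le|\xi|\le\theta'^{-H}$. Third, with $r=\theta^H$, the process $G^{0,\theta}$ has the law of $r^\beta G^{0,1}(\cdot/r)$.

Finally, let $G$ be a centered Gaussian process, $\mathcal E$ a measurable set of paths, and $\psi$ a function with Cameron–Martin norm $\|\psi\|_G$. The Cameron–Martin formula and Hölder's inequality give (see [1])
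$$
\Big|\sqrt{-\log P(G+\psi\in\mathcal E)}-\sqrt{-\log P(G\in\mathcal E)}\Big|\le\|\psi\|_G/\sqrt2 .\tag{2.4}
$$

## 3. Proof of Theorem 1.1

We first couple the local time with the Gaussian field and estimate the relevant probabilities for that field. We then bound, from above and from below, the probability that a most visited site comes close to the origin.

**Proposition 3.1.** *Let $\beta\le2$. There is $\kappa>0$ such that the following holds for all small $\theta$. Let $0\le\theta'<\theta$, $I\subset[2,\infty)$, $|I|\le T$ and $T\ge1$. Suppose that $N(\epsilon)\le\theta^{-\kappa}$ and $\sup_I|h'|\le\theta^{-\kappa}$, and put $\ell=L_I^\theta(0)$. On an extension of the probability space there is a copy $G$ of $G^{\theta',\theta}$, independent of $\mathcal G_\theta$, such that*
$$
\mathbf P\Big(\big[L_I^{\theta'}-L_I^\theta-\sqrt\ell\,G\big]_\epsilon>\theta^\kappa\sqrt T\Big)\le\exp(-\theta^{-\kappa}).
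$$

*Proof.* We work under $\mathbf P$ and divide the argument into four steps.

*Step 1.* Let $\mu=\nu_x\pm\nu_y$, so that $\|\mu\|\le c$ by Lemma A.1, and let $f_a=\mu*\varphi_a$. As $a$ decreases from $\theta$ to $\theta'$,
$$
\mu(L^a_I)=\int_If_a(B_s^a)\,ds
$$
is a continuous $(\mathcal G_a)$-martingale. By Itô's formula its total quadratic variation is
$$
\begin{aligned}
Q(\mu)&=\int_{\theta'}^\theta\int_{\mathbb R}\Big(a^{H-1}\int_If_a'(B_s^a)\chi\Big(\frac{s-u}a\Big)ds\Big)^2du\,da\\
&=\int_{\theta'}^\theta a^{2H-1}\iint_{I^2}k\Big(\frac{t-s}a\Big)f_a'(B_s^a)f_a'(B_t^a)\,ds\,dt\,da .
\end{aligned}\tag{3.1}
$$
Let $\Sigma(\mu)$ be the variance in (2.3). In the next two steps we show that, for some $\kappa_1>0$,
$$
Q(\mu)-\ell\,\Sigma(\mu)\preceq\theta^{\kappa_1}T.\tag{3.2}
$$
We use an intermediate scale $\vartheta=\theta^\alpha$ and put $\rho=\vartheta^{3H}$. Here $\alpha\in(0,1/6)$ is a small constant depending only on $H$. We may assume that $\sup_I|h'|\le\vartheta^{-1}$.

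*Step 2.* Cut the range of $u$ in (3.1) into at most $cT/\vartheta$ consecutive intervals $J_j$ of length $\vartheta$, and write $Q(\mu)=\sum_jQ_j$ accordingly. The term $Q_j$ is at most the quadratic variation associated with $I\cap(J_j\cup J_{j+1})$ in place of $I$. Lemma 2.1 and the Burkholder–Davis–Gundy inequality give $Q_j\preceq\vartheta^{1-H}$ and $Q(\mu)\preceq T$.

Given $\mathcal G_\vartheta$, the variable $Q_j$ depends only on the noise with $u\in J_{j-1}\cup J_j\cup J_{j+1}$. We apply symmetrization and Khintchine's inequality within each residue class modulo $3$, and use $\sum Q_j^2\le Q(\mu)\max Q_j$. This gives
$$
\big\|Q(\mu)-\mathbf E[Q(\mu)\mid\mathcal G_\vartheta]\big\|_{L^p}\le cp^c\big(T\,(T/\vartheta)^{1/p}\,\vartheta^{1-H}\big)^{1/2}.
$$
It is enough to consider $p\ge2/(1-H)$, so the difference is $\preceq T\vartheta^{(1-H)/4}$.

*Step 3.* We now compute $\mathbf E[Q(\mu)\mid\mathcal G_\vartheta]$. Write $|\cdot|_2$ for the norm of $L^2(\mathbb R)$. Let $\kappa_0=1-H$ if $\beta\le1$, and $\kappa_0=1-3H>0$ if $\beta>1$. Then
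$$
\int_0^1a^{2H}\big(|f_a'|_2^2+a^{2H}|f_a''|_2^2\big)da\le c,\qquad
\int_0^\theta a^{2H}|f_a'1_{\{|z|>2\rho\}}|_2^2\,da\le c\rho^{-4}\theta^{\kappa_0}.\tag{3.3}
$$
The first bound follows from Plancherel's identity and $\|\mu\|\le c$. For the second it suffices to take $\mu=\nu_x$. If $|x|\ge\rho$, then $w(x)\ge\rho^2$. Hence $|f_a'|_2$ is at most $c\rho^{-2}a^{-3H/2}$ when $\beta\le1$, and at most $c\rho^{-2}a^{-5H/2}$ when $\beta>1$. If $|x|<\rho$, Taylor's formula gives $|f_a'(z)|\le\sup_{|y|\le\rho}(|\varphi_a''|+|\varphi_a'''|)(z-y)$. Since $\rho\ge a^{H/2}$, it follows that $|f_a'1_{\{|z|>2\rho\}}|_2\le c$. This proves (3.3).

Fix $a\le\theta$ and $s,t\in I$ with $t-s=au$, $|u|\le1$. Put $Y=\vartheta^{-1}+|B_t^\vartheta-B_s^\vartheta|/a$, so that $Y\preceq\vartheta^{-1}$. Given $\mathcal G_\vartheta$, the variables $B_s^a$ and $B_t^a$ are jointly Gaussian with equal variances. Their difference $D=B_t^a-B_s^a$ is therefore independent of their average. The average has variance $\sigma^2\vartheta^{2H}-O(a^{2H})$, and its density $\tilde\varphi$ satisfies
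$$
|\tilde\varphi(z)-\varphi_\vartheta(B_s^\vartheta)|\le c\min\{\vartheta^{-H},\ \vartheta^{-2H}(|z|+a^H+aY)\}.
$$
We have
$$
\mathbf E[f_a'(B_s^a)f_a'(B_t^a)\mid\mathcal G_\vartheta]=\mathbf E\Big[\int f_a'(z-D/2)f_a'(z+D/2)\tilde\varphi(z)\,dz\ \Big|\ \mathcal G_\vartheta\Big].
$$

We make two replacements on the right. First we replace $\tilde\varphi(z)$ by $\varphi_\vartheta(B^\vartheta_s)$. To bound the error we separate $|z-D/2|\le2\rho$ from its complement and use $\mathbf E[|D|\mid\mathcal G_\vartheta]\le a^H+aY$. The remaining integral is Lipschitz in $D$ with constant $|f_a'|_2|f_a''|_2$. Next we replace $D$ by a centered normal variable of variance $a^{2H}v(u)$. This amounts to subtracting the conditional mean and adding an independent normal variable of variance at most $ca^2\vartheta^{2H-2}$. The result is
$$
\frac{\varphi_\vartheta(B_s^\vartheta)}{2\pi}\int|\hat\mu(\xi)|^2\xi^2e^{-a^{2H}(\sigma^2+v(u)/2)\xi^2}d\xi,\tag{3.4}
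$$
with an error of at most
$$
c\vartheta^{-2H}(\rho+aY)|f_a'|_2^2+c\vartheta^{-H}|f_a'|_2\big(|f_a'1_{\{|z|>2\rho\}}|_2+aY|f_a''|_2\big).
$$

Inserted in (3.1), the term (3.4) gives $L_I^\vartheta(0)\Sigma(\mu)$, up to $c\theta\vartheta^{-H}$ from the endpoints of $I$. By (3.3) and Minkowski's inequality,
$$
\mathbf E[Q(\mu)\mid\mathcal G_\vartheta]-L_I^\vartheta(0)\Sigma(\mu)\preceq T\big(\vartheta^H+\theta^{1-H}\vartheta^{-3}+\vartheta^{-H}\rho^{-2}\theta^{\kappa_0/2}\big).
$$
For small $\alpha$ each term in parentheses is a positive power of $\theta$. Also $L_I^\vartheta(0)-\ell\preceq T\vartheta^\kappa$ by Lemma 2.1(iii). This proves (3.2).

*Step 4.* Take the set $\{x_1,\dots,x_m\}$ of Lemma A.1(c) with $\eta=\theta^{\kappa_2}$. If $\kappa_2$ and the constant $\kappa$ in the hypothesis are small, then $m\le\theta^{-\kappa_1/4}$. Let $M$ be the vector martingale $(\nu_{x_i}(L_I^a-L_I^\theta))_{i\le m}$, let $Q$ be its final bracket matrix, and let $\Sigma$ be the covariance matrix of $(\nu_{x_i}(G^{\theta',\theta}))_{i\le m}$. By polarization and (3.2), $\|Q-\ell\Sigma\|_{\rm op}\preceq m\theta^{\kappa_1}T$. Hence, outside an event of probability $\exp(-\theta^{-\kappa})$,
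$$
\|Q-\ell\Sigma\|_{\rm op}\le\Delta:=\theta^{\kappa_1/2}T.\tag{3.5}
$$

The matrix $C=\ell\Sigma+2\Delta\,\mathrm{Id}$ is $\mathcal G_\theta$-measurable. Let $\tau$ be the first moment at which $C-\langle M\rangle$ is singular, or the final moment if there is none. With an independent standard normal vector $\zeta$, put
$$
\Gamma=M_\tau+(C-\langle M\rangle_\tau)^{1/2}\zeta .
$$
Given $\mathcal G_\theta$, the stopped martingale $\exp(i\lambda\cdot M+\lambda\cdot\langle M\rangle\lambda/2)$ is bounded. Therefore $\mathbf E[e^{i\lambda\cdot\Gamma}\mid\mathcal G_\theta]=e^{-\lambda\cdot C\lambda/2}$. On an extension of the space we may thus write
$$
\Gamma=\sqrt\ell\,(\nu_{x_i}(G))_{i\le m}+\sqrt{2\Delta}\,\zeta',
$$
where $G$, the standard normal vector $\zeta'$ and $\mathcal G_\theta$ are independent.

Let $F=L_I^{\theta'}-L_I^\theta-\sqrt\ell\,G$. On (3.5), $\tau$ is the final moment, so
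$$
\max_i|\nu_{x_i}(F)|\le\sqrt{3\Delta}\,(|\zeta|+|\zeta'|)\preceq\theta^{\kappa_1/8}\sqrt T .
$$
Since $\ell\preceq T$, the function $F$ has size $\sqrt T$. Lemma A.1(c) and (2.1) finish the proof. $\square$

The function $q$ enters through the next result.

**Proposition 3.2.** *Let $\beta\le2$, $\epsilon\to0$ and $N=N(\epsilon)$, and let $\theta=\theta(\epsilon)$ satisfy $\log(1/\theta)\asymp\log N$. Put $r=\theta^H$ and $G=G^{0,\theta}$, and define $r_0$ by $q(r_0)=\theta^4$.*

*(i) With probability at most $e^{-N+o(N)}$ there is $\lambda\in\mathbb R$ such that*
$$
G(x)-G(0)\le\lambda x+N^{-2}w(x)\qquad\text{for }\epsilon\le|x|\le r_0 .
$$

*(ii) Let $\beta>1$ and $b(x)=x^2\max(|x|,r)^{\beta-2}$. With probability at least $e^{-N-o(N)}$,*
$$
RG(x)\le-\frac{w(x)}{\log N}+3b(x)\log N\qquad\text{for }\epsilon\le|x|\le1 .
$$

*(iii) Let $\beta>1$ and $\sqrt\theta\le\theta_1\le1$. With probability at least $\exp(-O(\log^5N))$,*
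$$
RG^{\theta,\theta_1}(x)\le-b(x)\log^2N\qquad\text{for }|x|\le\theta_1^H .
$$

*Proof. Step 1.* We construct the shifts to be used in (2.4). Let $[\xi_1,\xi_2]$ be an interval on which the spectral density is at least $\kappa\xi^{-1-2\beta}$, let $g\ge0$, and put
$$
\psi(x)=\int_{\xi_1}^{\xi_2}\cos(x\xi)\,g(\xi)\,\xi^{-1-\beta}d\xi .
$$
Its squared Cameron–Martin norm is at most $c\int_{\xi_1}^{\xi_2}g^2\,d\xi/\xi$, and
$$
R\psi(x)\le-\kappa x^2\int_{\xi_1}^{\xi_2}1_{\{\xi|x|\le2\}}\,g(\xi)\,\xi^{1-\beta}d\xi\le0 .\tag{3.6}
$$
For (i) and (ii) take $[\xi_1,\xi_2]=[1/r,2/\epsilon]$, with $g=1$ if $\beta<2$ and $g(\xi)=(\log e\xi)^{-1/2}$ if $\beta=2$. Then $\|\psi\|_G^2\le cN$. For $\epsilon\le|x|\le r$,
$$
R\psi(x)\le\begin{cases}-\kappa|x|^\beta,&\beta<2,\\ -\kappa\big(w(x)-x^2\sqrt{\log(e/r)}\big),&\beta=2.\end{cases}\tag{3.7}
$$

*Step 2.* We prove (i). By (3.7), $R\psi/N\le-2N^{-2}w$ on $\epsilon\le|x|\le r_0$. In view of (2.4), it suffices to bound the probability of the event $E$ obtained on replacing $+N^{-2}w$ by $-N^{-2}w$.

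Let $r_*=\epsilon\lfloor r_0/\epsilon\rfloor$. For $y\in\epsilon\mathbb Z\cap[0,r_*]$ consider the interval of slopes
$$
\Lambda_y=\{\lambda:\ G(y+x)-G(y)<\lambda x\ \text{ for all }x\in\epsilon\mathbb Z,\ 0<|x|\le r_*\}.
$$
These intervals are disjoint. Taking $x=\pm r_*$ shows that they all lie in one interval of length $4\sup_{|x|\le2r_0}|RG(x)|/r_*$. By stationarity and Lemma A.1(b),
$$
\frac{r_0}\epsilon\,E|\Lambda_0|\le\frac{c\,w(r_0)}{r_0}.
$$
On $E$ we have $|\Lambda_0|\ge N^{-2}\min_{\epsilon\le x\le r_0}w(x)/x\ge N^{-2}\epsilon/q(\epsilon)$. Since $w(r_0)/r_0^2\le\theta^{-8}$, it follows that $P(E)\le cN^2\theta^{-8}q(\epsilon)$.

*Step 3.* We prove (ii). Let $\epsilon'=\epsilon N^{-C}$, with $C$ a large constant, and put
$$
m_y=\sup_{|x|\le2\epsilon'}|G(y+x)-G(y)-xG'(y)| .
$$
Call $y$ *exposed* if both of the following hold:

- $|G'|\le r^{\beta-1}\log N$ on $[y-1,y+1]$;
- there are $\lambda$ and $x_0$, with $|x_0-y|\le\epsilon'$, such that $G(x)\le G(x_0)+\lambda(x-x_0)$ for $|x-y|\le r$.

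By Lemma A.2, every such $\lambda$ satisfies $|\lambda-G'(y)|\le2m_y/\epsilon'$.

Consider the event that $|G'|\le r^{\beta-1}\log N$ on $[-2,2]$ and
$$
G(r/2)\ge G(x)+3r^\beta\qquad\text{for }x\in[-2r,0]\cup[r,3r].
$$
By scaling, its probability is at least $\kappa$. Indeed, $G^{0,1}$ has full support in $C[-2,3]$ because its spectral density is positive almost everywhere, and its derivative on $[-2/r,2/r]$ is $O(\sqrt{\log N})$ in probability.

On this event, for every $|\lambda|\le r^{\beta-1}$ the maximum of $G(x)-\lambda x$ over $[-2r,3r]$ is attained in $(0,r)$. Hence
$$
2r^{\beta-1}\le\sum_{y\in\epsilon'\mathbb Z\cap[0,r]}\frac{4m_y}{\epsilon'}\,1_{\{y\text{ exposed}\}} .
$$
Taking expectations and using $r^{\beta-2}\ge1$, we get $E[m_0/w(\epsilon');\ 0\text{ exposed}]\ge\kappa q(\epsilon')$. By Lemma A.1(b), $m_0\preceq w(\epsilon')$. So, for a constant $c$ independent of $C$,
$$
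P\big(0\text{ exposed},\ m_0\le N^cw(\epsilon')\big)\ge e^{-N-o(N)} .
$$

On this last event, Lemma A.2 gives $RG(x)\le5m_0|x|/\epsilon'\le w(x)/N$ for $\epsilon\le|x|\le r$, provided $C$ is large. The bound on $G'$ gives $RG\le2b\log N$ for $r\le|x|\le1$. In that range $w=O(b\sqrt{\log N})$, so (3.6) and (3.7) yield $R\psi\le-\kappa w+O(b\sqrt{\log N})$ on all of $\epsilon\le|x|\le1$. Now add $c\psi/\log N$ to $G$. Its squared norm is $o(N)$, and (ii) follows from (2.4).

*Step 4.* We prove (iii). Write $G_1=G^{\theta,\theta_1}$. Lemma A.1(c) gives $[G_1]_r=O((\log\log N)^c)$ in probability. By (2.3),
$$
E\sup_{|x|\le r}|G_1''(x)|\le E|G_1''(0)|+2r\,E|G_1'''(0)|=O\big(r^{\beta-2}\sqrt{\log N}\big).
$$
Thus $RG_1\le b\log N$ on $[-1,1]$ with probability at least $1/2$. Now define $\psi$ with $[\xi_1,\xi_2]=[\theta_1^{-H},1/r]$ and $g=1$. Its squared norm is $O(\log N)$, and (3.6) gives $R\psi\le-\kappa b$ for $|x|\le\theta_1^H$. Add $c\psi\log^2N$ to $G_1$ and apply (2.4). $\square$

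In the next two proofs an event is called *negligible* if its probability is at most $N^{O(1)}e^{-N^2}$. By (2.1), if $X\preceq A$, then $|X|\le N^cA$ outside a negligible event.

**Proposition 3.3.** *Let $\beta\le2$. As $\epsilon\to0$,*
$$
P\big(\mathcal V_t\cap[-\epsilon,\epsilon]\ne\emptyset\ \text{for some }t\in[1,2]\big)\le q(\epsilon)^{1-o(1)} .
$$

*Proof.* Let $N=N(\epsilon)$, $T=N^{C_1}$, $\theta=N^{-C_2}$ and $\epsilon'=\epsilon N^{C_2}$. Here $C_1$ is large, and $C_2$ is large in terms of $C_1$. The exponents $c$ below depend on neither. Multiplying $\epsilon$ by a fixed power of $N$ changes $N(\epsilon)$ by $o(N)$. By scaling we may therefore replace the time interval $[1,2]$ by $[T,2T]$.

Gaussian tail bounds and Lemmas 2.1 and A.1 show that, outside a negligible event:

- $|B|\le N^2T^H$ and $|h'|\le N^2$ on $[0,2T]$;
- $\sup_{|x|\le2\epsilon}|RL_t(x)|\le N^cTw(\epsilon)$ for all $t\le2T$;
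- $L_J(0)+[L_J]_{\epsilon'}\le N^c$ for all intervals $J\subset[0,2T]$ with $|J|\le2$;
- $|L_I(0)-L_I^\theta(0)|\le1$ for $I=[2,j]$ and all integers $3\le j\le2T$.

Assume these bounds, and let $x_0\in\mathcal V_t$ with $|x_0|\le\epsilon$ and $t\in[T,2T]$. Since $\int L_t=t$, we have $L_t(x_0)\ge T^{1-H}/(2N^2)$. The second bound gives
$$
L_t(0)\ge L_t(x_0)-1,\qquad RL_t(x)\le w(x)\quad\text{for }\epsilon'\le|x|\le1 .
$$
For $\beta\le1$ this follows from $RL_t(x)\le RL_t(x_0)$, and for $\beta>1$ from Lemma A.2 with $\lambda=0$. With $I=[2,\lfloor t\rfloor]$ we obtain
$$
\ell=L_I^\theta(0)\ge T^{1-H}/(4N^2),\qquad RL_I(x)\le N^cw(x)\quad\text{for }\epsilon'\le|x|\le1.\tag{3.8}
$$

There are at most $2T$ possible intervals $I$, so it suffices to bound the probability of (3.8) for a fixed one. Let $q(r_0)=\theta^4$. We have $|(L_I^\theta)''|\le cT\theta^{-3H}$, and $x^2\le\theta^4w(x)$ for $|x|\le r_0$. Hence on $[-r_0,r_0]$ the function $RL_I^\theta$ differs from a linear function by at most $w$.

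Apply Proposition 3.1 with $\theta'=0$ and with $\epsilon'$ in place of $\epsilon$. Outside a negligible event, (3.8) implies that for some $\lambda$,
$$
G(x)-G(0)\le\lambda x+N^c\ell^{-1/2}w(x)\le\lambda x+N(\epsilon')^{-2}w(x),\qquad\epsilon'\le|x|\le r_0 .
$$
By Proposition 3.2(i) this has probability at most $e^{-N+o(N)}$. $\square$

We turn to the lower bound for $H<1/3$. It is stated conditionally on the past, as the Borel–Cantelli argument requires.

**Proposition 3.4.** *Let $\beta>1$, $N\to\infty$ and $T=N^{1/10}$. Define $\epsilon$ by $N(\epsilon)=N$ if $\beta\le2$, and set $\epsilon=0$ if $\beta>2$. There are events $\Omega_N\in\mathcal F_1$, with $P(\Omega_N)\to1$, such that uniformly on $\Omega_N$,*
$$
P\big(\mathcal V_t\subset[-\epsilon,\epsilon]\ \text{for some }t\in[T,2T]\ \big|\ \mathcal F_1\big)\ge e^{-N-o(N)} .
$$

*Proof.* Put $\mathcal N(F)=[F]_\epsilon+|F'(0)|+\sup_{|x|\le N^2}|F(x)|$. By Lemma A.1, $\mathcal N(F)\preceq A\log^cN$ whenever $F$ has size $A$. We treat in turn the large, intermediate and small scales.

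*Step 1.* Let $B^-_t=E[B_t\mid\mathcal F_1]$, and let $h^+$ be the part of (2.2) coming from $\{u>1,\ a>1\}$. Then $h^+$ is independent of $\mathcal F_1$, and $h=B^-+h^+$ on $[2,\infty)$. Let $\Omega_N$ be the event
$$
\sup_{[0,2T]}|B^-|\le T,\qquad\sup_{[\sqrt T-2,\,2T]}|(B^-)'|\le T^{-1/3},\qquad\mathcal N(L_{[0,1]})\le T^{1/4}.
$$
For $t\ge2$ and $j=1,2$, the $j$th derivative of $B^-$ at $t$ has variance at most $ct^{2H-2j}$. So the second supremum has mean at most $cT^{(H-1)/2}=o(T^{-1/3})$. It follows that $P(\Omega_N)\to1$. We condition on $\mathcal F_1$ and assume that $\Omega_N$ holds.

We now steer $h$. Put $T'=T^{3/4}$, and let $y(t)$ equal $0$ for $t\le T$, $1$ on $(T,T+T']$, and $-1$ afterwards. Let $\Phi$ be the probability density on $[0,2]$ proportional to $\int_1^2a^{H-1}\chi(t/a)\,da$, and let $f=(y-B^-)1_{[\sqrt T-2,2T]}$. Shifting $W$ by a suitable constant multiple of $f(u)1_{[1,2]}(a)$ adds $\Phi*f$ to $h^+$. This shift has squared norm at most $cT^3$.

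Šidák's inequality [19] states that $P(|X_i|\le a_i\ \forall i)\ge\prod_iP(|X_i|\le a_i)$ for a centered Gaussian vector $X$. Thus $|(h^+)'|\le T^{-2}$ on a grid of mesh $T^{-6}$ in $[0,2T]$, with probability at least $\exp(-cT^7\log T)$. On the other hand, $P(\sup_{[0,2T]}|(h^+)''|>T^4)\le\exp(-\kappa T^8)$. Since $h^+_0=0$, (2.4) shows that $\|h^+-\Phi*f\|_{C^1[0,2T]}\le5/T$ with conditional probability at least $e^{-T^8}=e^{-o(N)}$. On this event, which belongs to $\mathcal A_1$,
$$
|h-\Phi*y|\le3T^{-1/3}\ \text{ and }\ |h'|\le c\ \text{ on }[\sqrt T,2T],\qquad|B^-+h^+|\le3T\ \text{ on }[0,2T].\tag{3.9}
$$
From now on we work under $\mathbf P$ and assume (3.9).

*Step 2.* Let $\mathcal T=[T+T',T+3T']$ and $\bar L_t=L^1_{[2,t]}$. By (3.9), uniformly in $t\in\mathcal T$,
$$
\bar L_t=T\varphi_1+O(T^{3/4})\ \text{ in }C^2(\mathbb R),\qquad\bar L_t'(0)=\varphi_1'(-1)\int_T^ty(s)\,ds+O(T^{2/3}).
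$$
Hence $R\bar L_t(x)\le-\kappa Tx^2$ for $|x|\le1$, and $\bar L_t(x)\le\bar L_t(0)-\kappa T$ for $|x|\ge1$. Moreover, $\bar L_t'(0)$ passes from above $\kappa T^{3/4}$ to below $-\kappa T^{3/4}$ as $t$ crosses $\mathcal T$.

Put $U_t=L_t-\bar L_t$. Suppose that $\sup_{[0,2T]}|B|\le N^2$ and that, for all $t\in\mathcal T$,
$$
|U_t'(0)|+\sup_{|x|\le N^2}|U_t(x)|\le T^{2/3},\qquad RU_t(x)\le T^{2/3}x^2\quad\text{for }\epsilon\le|x|\le1.\tag{3.10}
$$
By continuity, $L_t'(0)=0$ for some $t\in\mathcal T$. At that time $L_t(x)<L_t(0)$ for all $|x|>\epsilon$, so $\mathcal V_t\subset[-\epsilon,\epsilon]$.

The bound on $|B|$ fails only on a negligible event. It therefore remains to show that (3.10) has $\mathbf P$-probability at least $e^{-N-o(N)}$. Lemmas 2.1 and A.1 give $\sup_{t\in\mathcal T}\mathcal N(U_t)\preceq\sqrt T\log^cN$. If $\beta>2$, then $w(x)=x^2$, so this probability tends to one. We assume from now on that $\beta\le2$.

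*Step 3.* Let $I=[\sqrt T,T]$, $\theta_1=T^{-1/100}$ and $\theta=N^{-C}$, where $C$ is a large constant. Define $b$ and $r_0$ as in Proposition 3.2. Write
$$
U_t=O_t+O^*+(L_I^{\theta_1}-L_I^1)+(L_I^\theta-L_I^{\theta_1})+(L_I-L_I^\theta).
$$
Here $O^*$ is the sum of $L_J-L_J^1$ over the two intervals of length $\theta$ adjacent to $I$. The term $O_t$ is $L_{[0,2]}$ plus the sum of $L_J-L^1_J$ over $J=[2,\sqrt T-\theta]$ and $J=[T+\theta,t]$. Note that $O_t$ is measurable with respect to the $\sigma$-field $\mathcal G_\theta$ attached to $I$.

Outside an event of probability $\exp(-T^\kappa)$,
$$
\begin{gathered}
\sup_{t\in\mathcal T}\mathcal N(O_t)\le T^{2/5},\qquad\mathcal N(L_I^{\theta_1}-L_I^1)+\mathcal N(L_I^\theta-L_I^{\theta_1})\le T^{0.51},\\
\sup_{[-1,1]}|(L_I^{\theta_1}-L_I^1)''|\le T^{3/5}.
\end{gathered}\tag{3.11}
$$
The first two bounds follow from Lemmas 2.1 and A.1, since $O_t$ involves intervals of total length $O(T^{3/4})$. For the last, note that the second and third derivatives at a point are sums of at most $T$ centered, one-dependent variables bounded by $c\theta_1^{-4H}$. On (3.11), both $L_I^{\theta_1}(0)$ and $L_I^\theta(0)$ are asymptotic to $T\varphi_1(0)$.

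Let $E\in\mathcal G_\theta$ be the event that (3.11) holds and that
$$
R(L_I^\theta-L_I^{\theta_1})(x)\le T^{1/2-\kappa}w(x)-\kappa\sqrt T\,b(x)\log^2N\qquad\text{for }0<|x|\le\theta_1^H .\tag{3.12}
$$
For $|x|\le r_0$ this inequality is automatic. Indeed, the left side and the last term are both $O(T\theta^{-1}x^2)$, while $x^2\le\theta^4w(x)$. For $|x|\ge r_0$ we apply Proposition 3.1 to the scales $\theta<\theta_1$, with $r_0$ in place of $\epsilon$. This is allowed because $N(r_0)=O(\log N)$, and the coupling fails with probability at most $\exp(-T^\kappa)$. Proposition 3.2(iii) now gives
$$
\mathbf P(E)\ge\exp(-O(\log^5N))-2\exp(-T^\kappa)=e^{-o(N)} .
$$

For $\theta_1^H\le|x|\le1$, both $w(x)$ and $b(x)$ are at most $T^{1/100}x^2$. Combining this with (3.11) and (3.12), we find that on $E$, for all $t\in\mathcal T$ and $\epsilon\le|x|\le1$,
$$
R(O_t+L_I^\theta-L_I^1)(x)\le cT^{3/5}x^2+T^{1/2-\kappa}w(x)-\kappa\sqrt T\,b(x)\log^2N .\tag{3.13}
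$$

*Step 4.* Apply Proposition 3.1 to the scales $0<\theta$, with $\ell=L_I^\theta(0)$. If $C$ is large, then outside a negligible event
$$
[L_I-L_I^\theta-\sqrt\ell\,G]_\epsilon\le1,\qquad\mathcal N(O^*)\le1,\qquad|(L_I-L_I^\theta)'(0)|+\sup_{|x|\le N^2}|L_I-L_I^\theta|\le1 .
$$
The second bound comes from Lemma 2.1(i). The third comes from Lemma 2.1(iii), used on a grid of mesh $\theta$, together with Lemma A.1(a).

Since $G$ is independent of $E$, these bounds, the event $E$ and the event of Proposition 3.2(ii) hold together with probability at least $e^{-N-o(N)}$. In that case
$$
R(O^*+L_I-L_I^\theta)(x)\le-\kappa\sqrt T\,\frac{w(x)}{\log N}+c\sqrt T\,b(x)\log N,\qquad\epsilon\le|x|\le1 .
$$
Add this to (3.13). For large $N$ the coefficients of $w$ and $b$ in the sum are both negative, so $RU_t(x)\le cT^{3/5}x^2$. The first part of (3.10) follows from (3.11) and the bounds just obtained. $\square$

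For $H\ge1/3$ it is enough to consider deterministic times.

**Proposition 3.5.** *Let $\gamma<1$. Almost surely, $\liminf_{t\to\infty}t^{-H}(\log t)^\gamma\max_{x\in\mathcal V_t}|x|=0$.*

*Proof.* Write $L_I^*=\sup_xL_I(x)$. Lemma A.1(a) and the Gaussian tail of $\sup_{[0,1]}|B|$ give
$$
L^*_{[0,1]}\preceq1,\qquad\sup_{|x-y|\le r}|L_1(x)-L_1(y)|\preceq r^\kappa.\tag{3.14}
$$
For small $\tau$ let $\Delta=L^*_{[0,1]}-L^*_{[\tau,1]}$. By scaling and the stationarity of increments, for some $\kappa_3>0$,
$$
E\Delta=(1-(1-\tau)^{1-H})EL^*_{[0,1]}\ge2\kappa_3\tau,\qquad0\le\Delta\le L^*_{[0,\tau]}\preceq\tau^{1-H}.
$$
Hölder's inequality with a large exponent gives $P(\Delta>\kappa_3\tau)\ge\tau^{H+o(1)}$.

Let $\epsilon=\tau^H\log(1/\tau)$ and $\Xi_\tau(F)=\sup_{\mathbb R}F-\sup_{|x|\ge\epsilon}F$. If $\sup_{[0,\tau]}|B|<\epsilon$, then $\Xi_\tau(L_1)\ge\Delta$. This condition fails with probability smaller than any power of $\tau$. Therefore
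$$
P(\Xi_\tau(L_1)>\kappa_3\tau)\ge\tau^{H+o(1)}.\tag{3.15}
$$

Fix a small $\delta>0$, and let $t_n=\exp(n^{1+\delta})$ and $\tau_n=n^{-(1-\delta)/H}$. Let $L^{(n)}$ be the local time on $[0,1]$ of $B^{(n)}_s=t_n^{-H}B_{t_ns}$. Define $\tilde B^{(n)}$ in the same way, keeping in (2.2) only the scales $\sqrt{t_{n-1}t_n}<a\le\sqrt{t_nt_{n+1}}$. The processes $\tilde B^{(n)}$ are independent, and $E\sup_{[0,1]}|B^{(n)}-\tilde B^{(n)}|\le c\exp(-\kappa n^\delta)$. Put
$$
\tilde L^{(n)}(x)=\int_0^1\varphi_{a_n}(x-\tilde B_s^{(n)})\,ds,\qquad a_n=\exp(-n^{\delta/2}).
$$
By (3.14), $E\sup_x|L^{(n)}-\tilde L^{(n)}|\le ca_n^\kappa+ca_n^{-2H}\exp(-\kappa n^\delta)$, which decays faster than any power of $n$.

By (3.15), the independent events $\{\Xi_{\tau_n}(\tilde L^{(n)})>\kappa_3\tau_n/2\}$ have nonsummable probabilities. The two Borel–Cantelli lemmas show that $\Xi_{\tau_n}(L^{(n)})>0$ infinitely often. For those $n$, every $x\in\mathcal V_{t_n}$ satisfies $|x|\le t_n^Hn^{-1+\delta+o(1)}$. It suffices to choose $\delta$ with $(1+\delta)\gamma<1-\delta$. $\square$

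*Proof of Theorem 1.1.* Note that $q(\epsilon)=\epsilon^{1/\gamma_H}$ when $H>1/5$. Fix a small $\delta>0$.

Suppose that $H\ge1/5$, and define $\epsilon_n$ by $q(\epsilon_n)=n^{-1-\delta}$. By Proposition 3.3, scaling and the Borel–Cantelli lemma, almost surely $|V_t|>\epsilon_n2^{nH}$ for all large $n$ and all $t\in[2^n,2^{n+1}]$. We have $\epsilon_n=n^{-(1+\delta)\gamma_H}$ if $H>1/5$, and $\epsilon_n=\exp(1-n^{2+2\delta})$ if $H=1/5$. This gives the infinite limits in (i) and (ii). Letting $\epsilon\to0$ in Proposition 3.3 and using scaling, we also see that $0\notin\mathcal V_t$ for all $t>0$.

For $H\ge1/3$, the zero limit in (i) is Proposition 3.5.

Suppose that $H<1/3$. For large $n$ let $N_n=(1-\delta)\log n$, and let $T_n$ and $\epsilon_n$ now be the corresponding quantities in Proposition 3.4. Define $s_n$ by $s_{n+1}=2T_ns_n$, starting from $1$, so that $\log s_n=n^{1+o(1)}$. The event
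$$
E_n=\big\{\mathcal V_t\subset[-\epsilon_ns_n^H,\ \epsilon_ns_n^H]\ \text{for some }t\in[T_ns_n,s_{n+1}]\big\}
$$
belongs to $\mathcal F_{s_{n+1}}$. By Proposition 3.4 and the scaling of $W$, for large $n$ we have $P(E_n\mid\mathcal F_{s_n})\ge n^{-1}1_{\Omega_n'}$, where $P(\Omega_n')\to1$. The ratio $(\log m)^{-1}\sum_{n\le m}n^{-1}1_{\Omega_n'}$ tends to $1$ in $L^1$, so the series diverges almost surely. By Lévy's conditional Borel–Cantelli lemma, infinitely many $E_n$ occur. Finally,
$$
\epsilon_n=\begin{cases}n^{-(1-\delta)\gamma_H},&1/5<H<1/3,\\ \exp(1-n^{2-2\delta}),&H=1/5,\\ 0,&H<1/5.\end{cases}
$$
Since $\delta$ is arbitrary, the remaining statements follow. $\square$

**Remark.** Our estimates identify the relevant probability only up to a factor $q(\epsilon)^{o(1)}$. They do not decide the boundary cases $\gamma=\gamma_H$ in (i) and $\gamma=2$ in (ii). For $H=1/2$, the lower limit at $\gamma=1$ is zero [13].

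## Appendix

This appendix contains the chaining estimates and an elementary fact about supporting lines.

**Lemma A.1.** *Let $F$ be a continuous random function of size $A$, and let $0<r\le1$ and $K\ge2$.*

*(a) We have*
$$
\sup_{|x|\le K}|F(x)|\preceq A\log^cK,\qquad\sup_{|x|\le K,\,|y|\le r}|F(x+y)-F(x)|\preceq Ar^\kappa\log^cK .
$$
*If $\beta>1$, then $F$ is $C^1$ and $F'(0)\preceq A$.*

*(b) $\sup_{|x|\le r}|RF(x)|\preceq Aw(r)$.*

*(c) If $\beta>2$, then $[F]_0\preceq A$. If $\beta\le2$, then $\|\nu_x\|\le c$ and $[F]_\epsilon\preceq A\log^cn$, where $n=2+N(\epsilon)$. Moreover, for $0<\eta\le1$ there are $m\le(n/\eta)^c$ deterministic points $x_i$, with $\epsilon\le|x_i|\le1$ and not depending on $F$, such that*
$$
[F]_\epsilon-\max_i|\nu_{x_i}(F)|\preceq A\eta\log^c(n/\eta).
$$

*(d) For $F=L_J$ in the setting of Lemma 2.1(i), or $F=L_J-L_J^1$ under $\mathbf P$, the bounds on these seminorms hold with $A=1$ even after taking the supremum over all subintervals $J$ of a unit interval. If $\beta>1$, then $t\mapsto L_t'(0)$ is continuous.*

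*Proof.* We use the following standard consequence of dyadic chaining and the bound on maxima stated after (2.1). Let $X$ be a continuous process with $X_z-X_{z'}\preceq A\,d(z,z')$. Suppose that, for some $n\ge2$ and every $\eta\le1$, its index set is covered by $(n/\eta)^c$ balls of radius $\eta$. Then
$$
\sup_{d(z,z')\le\eta}|X_z-X_{z'}|\preceq A\eta\log^c(n/\eta).\tag{A.1}
$$

Since $1/H=1+2\beta$, for every integer $0\le j<\beta$ we have $\|\delta_x^{(j)}\|\le c$ and $\|\delta_x^{(j)}-\delta_y^{(j)}\|\le c|x-y|^\kappa$. Mollification, Kolmogorov's criterion and (A.1) give (a). When $\beta>2$ they also give $\sup_{[-1,1]}|F''|\preceq A$, and hence (b) and (c) in that case.

Let $\beta\le2$. The Fourier transform of $\mu_x=w(x)\nu_x$ is bounded by $c\min(1,|x\xi|)$ if $\beta\le1$, and by $c\min(|x\xi|,|x\xi|^2)$ if $\beta>1$. Integration gives $\|\mu_x\|\le cw(x)$. We claim that, for $0<y<x\le1$,
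$$
\|\nu_x-\nu_y\|\le c\,|N(x)-N(y)|^\kappa.\tag{A.2}
$$

If $\beta<2$, we may assume that $x\le2y$. Then $\|\mu_x-\mu_y\|$ is at most $cw(x-y)$ when $\beta\le1$, and at most $c(x-y)^\beta+c(x-y)y^{\beta-1}$ when $\beta>1$. In both cases (A.2) follows.

If $\beta=2$, write $\hat\mu_x(\xi)/x^2=\xi^2g(x\xi)$, where $g(z)=(e^{-iz}-1+iz)/z^2$. The function $g$ is bounded and $g'$ is integrable. Therefore
$$
\Big\|\frac{\mu_x}{x^2}-\frac{\mu_y}{y^2}\Big\|^2\le c\int|g(x\xi)-g(y\xi)|\,\frac{d\xi}{|\xi|}\le c\log(x/y).
$$
Hence $\|\nu_x-\nu_y\|^2\le c\big(1-\log(e/x)/\log(e/y)\big)$, which gives (A.2).

Negative arguments are handled by symmetry. Now (c) follows from (A.1) and (A.2). The same argument gives $\sup_{r/2\le|x|\le r}|RF(x)|\preceq Aw(r)$, and summing over dyadic annuli proves (b).

In (d), the function attached to $J$ has size $|J|^{(1-H)/2}$. The bounds follow by decomposing $J$ into dyadic intervals, and the continuity follows from Kolmogorov's criterion. $\square$

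**Lemma A.2.** *Let $\beta>1$, let $F$ be $C^1$, and let $|x_0|\le\epsilon\le r/2$. Suppose that $F(x)\le F(x_0)+\lambda(x-x_0)$ for $|x|\le r$, and put $m=\sup_{|x|\le2\epsilon}|RF(x)|$. Then*
$$
|\lambda-F'(0)|\le\frac{2m}\epsilon,\qquad RF(x)\le\frac{5m|x|}\epsilon\quad\text{for }\epsilon\le|x|\le r .
$$

*Proof.* The hypothesis reads $RF(x)\le RF(x_0)+(\lambda-F'(0))(x-x_0)$. Choose $x=\pm2\epsilon$ so that the last term is at most $-|\lambda-F'(0)|\epsilon$. This gives the first bound. Substituting it back gives the second. $\square$

## References

[1] Aurzada, F. and Dereich, S. (2013). Universality of the asymptotics of the one-sided exit problem for integrated processes. *Ann. Inst. Henri Poincaré Probab. Stat.* **49** 236–251.

[2] Bass, R. F. (2023). The rate of escape of the most visited site of Brownian motion. *Electron. J. Probab.* **28**. arXiv:1303.2040.

[3] Bass, R. F., Eisenbaum, N. and Shi, Z. (2000). The most visited sites of symmetric stable processes. *Probab. Theory Related Fields* **116** 391–404.

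[4] Bass, R. F. and Griffin, P. S. (1985). The most visited site of Brownian motion and simple random walk. *Z. Wahrsch. Verw. Gebiete* **70** 417–436.

[5] Eisenbaum, N. and Khoshnevisan, D. (2002). On the most visited sites of symmetric Markov processes. *Stochastic Process. Appl.* **101** 241–256.

[6] Erdős, P. and Révész, P. (1984). On the favourite points of a random walk. In *Mathematical Structures, Computational Mathematics, Mathematical Modelling* **2** 152–157. Sofia.

[7] Geman, D. and Horowitz, J. (1980). Occupation densities. *Ann. Probab.* **8** 1–67.

[8] Hong, M., Liu, H. and Xu, F. (2023). Limit theorems for additive functionals of some self-similar Gaussian processes. arXiv:2305.13146.

[9] Hu, Y., Nualart, D. and Xu, F. (2014). Central limit theorem for an additive functional of the fractional Brownian motion. *Ann. Probab.* **42** 168–203.

[10] Jaramillo, A., Nourdin, I., Nualart, D. and Peccati, G. (2023). Limit theorems for additive functionals of the fractional Brownian motion. *Ann. Probab.* **51**.

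[11] Lê, K. (2022). Quantitative John–Nirenberg inequality for stochastic processes of bounded mean oscillation. arXiv:2210.15736.

[12] Li, B., Xiao, Y. and Yang, X. (2017). On the favorite points of symmetric Lévy processes. arXiv:1711.04210.

[13] Lifshits, M. A. and Shi, Z. (2004). The escape rate of favorite sites of simple random walk and Brownian motion. *Ann. Probab.* **32** 129–152.

[14] Marcus, M. B. (2001). The most visited sites of certain Lévy processes. *J. Theoret. Probab.* **14** 867–885.

[15] Molchan, G. (1999). Maximum of a fractional Brownian motion: probabilities of small values. *Comm. Math. Phys.* **205** 97–111.

[16] Molchan, G. (2017). The inviscid Burgers equation with fractional Brownian initial data: the dimension of regular Lagrangian points. *J. Stat. Phys.* **167**. arXiv:1611.02521.

[17] Nualart, D. and Xu, F. (2013). Central limit theorem for an additive functional of the fractional Brownian motion II. *Electron. Commun. Probab.* **18**.

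[18] Shi, Z. and Tóth, B. (2000). Favourite sites of simple random walk. *Period. Math. Hungar.* **41** 237–249.

[19] Šidák, Z. (1967). Rectangular confidence regions for the means of multivariate normal distributions. *J. Amer. Statist. Assoc.* **62** 626–633.

[20] Sinai, Ya. G. (1992). Statistics of shocks in solutions of inviscid Burgers equation. *Comm. Math. Phys.* **148** 601–621.
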